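\documentclass[reqno]{amsart}
\usepackage{amssymb, amsmath, amsthm, enumerate, mathrsfs}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\sE}{\mathscr{E}}
\newcommand{\bV}{\mathbf{V}}
\newcommand{\bp}{\mathbf{p}}
\newcommand{\bc}{\mathbf{c}}
\newcommand{\bC}{\mathbf{C}}
\newcommand{\fK}{\mathfrak{K}}
\newcommand{\fL}{\mathfrak{L}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\ud}{\mathrm{d}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\cof}{cof}
\DeclareMathOperator{\inter}{int}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
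\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\begin{document}

\title{Endpoint and localised multilinear restriction}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove the endpoint multilinear restriction conjecture of Bennett, Carbery and Tao for transversal $C^2$ hypersurfaces, with no curvature hypothesis. This is a special case of a sharpening of the localised multilinear restriction theorem of Beltran, Duncan and Hickman. We remove the $R^\eps$ loss from their theorem whenever no critical subspace cuts one of the normal spaces, and reduce it to a power of $\log\log R$ in all cases. The proof passes through Kakeya--Brascamp--Lieb inequalities for H\"older perturbations of planes.
\end{abstract}

\maketitle

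\section{Introduction}

\subsection{Background}
Let $n\geq 2$ and $1\le d\le n$, and let $\Sigma\colon U\to\R^n$ be a $C^2$ embedding of an open neighbourhood of $0\in\R^d$. The extension operator of $S=\Sigma(U)$ is
\[
E_Sf(x):=\int_U e^{ix\cdot\Sigma(u)}f(u)\,\ud u .
\]
Bennett, Carbery and Tao \cite{BCT} showed that if $S_1,\dots,S_k$ are compact pieces of hypersurfaces whose unit normals are uniformly linearly independent, then
\begin{equation}\label{eq: BCT}
\int_{Q_R}\prod_{j=1}^k|E_{S_j}f_j|^{\frac2{k-1}}\le C_\eps R^\eps\prod_{j=1}^k\|f_j\|_2^{\frac2{k-1}},\qquad Q_R:=[-R,R]^n.
\end{equation}
The endpoint multilinear restriction conjecture asserts that \eqref{eq: BCT} holds with $\eps=0$. There is a corresponding conjecture for general Brascamp--Lieb data: see \cite{BBFL, Zhang} and \cite[\S2.1]{BBBCF}.

The Kakeya analogues were proved by Guth \cite{Guth} and Zhang \cite{Zhang}, and they allow one to replace $R^\eps$ with a power of $\log R$. For exponents larger than $\frac{2}{k-1}$ there is no loss in \eqref{eq: BCT}: see Tao \cite{Tao} and Bejenaru \cite{Bej2}. Recently, endpoint estimates have been obtained for curved hypersurfaces. Lewko settled the case of the paraboloid using a Monge--Amp\`ere equation (see the account in \cite[\S1]{HJ}), and Temur \cite{Temur} reached the smaller endpoint exponent which is available for $k<n$ under curvature hypotheses. To our knowledge, the conjecture for general hypersurfaces has remained open for all $k\geq3$.

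In another direction, Bejenaru \cite{Bej1,Bej2} found that \eqref{eq: BCT} improves when the $f_j$ are supported near submanifolds. Beltran, Duncan and Hickman \cite{BDH} extended this to nested submanifolds of any dimension, under a Brascamp--Lieb hypothesis. Their theorem also loses $R^\eps$, and this loss is the subject of the present paper.

\subsection{Brascamp--Lieb data}
A \emph{datum} $(\bV,\bp)$ consists of subspaces $V_1,\dots,V_k\le\R^n$ and exponents $p_1,\dots,p_k>0$. We call it \emph{transverse} if
\begin{equation}\label{eq: transverse}
\dim F\le\sum_{j=1}^kp_j\big(\dim F-\dim(F\cap V_j)\big)\qquad\text{for all }F\le\R^n.
\end{equation}
For $p_j\le 1$, this is the condition for finiteness of the regularised Brascamp--Lieb constant of linear surjections with kernels $V_j$ \cite{BCCT2}. A subspace $F$ is \emph{critical} if equality holds in \eqref{eq: transverse}.

\begin{definition}
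A transverse datum is \emph{unsplit} if, for every critical subspace $F$ and every $j$, either $V_j\subseteq F$ or $V_j\cap F=\{0\}$.
\end{definition}

\subsection{Main result}
We use the framework of \cite{BDH}, absorbing amplitudes into the functions $f_j$.

\begin{definition}
A \emph{nested family} consists of $S=\Sigma(U)$ together with embedded $C^2$ submanifolds $U=M_0\supseteq M_1\supseteq\dots\supseteq M_r\ni0$, where $r\geq0$ and $\dim M_r\geq1$. An \emph{ensemble} $\sE$ consists of $k$ nested families $(S_j,(M_{j,\ell})_{\ell=1}^{r_j})$ and exponents $q_j>0$. We write $m(j,\ell):=\dim M_{j,\ell-1}-\dim M_{j,\ell}$ and $p_j:=q_j/2$.

The \emph{inner datum} of $\sE$ is formed by $\bp$ and the normal spaces to $\Sigma_j(M_{j,r_j})$ at $\Sigma_j(0)$. The \emph{outer datum} is formed by $\bp$ and the normal spaces to $S_j$ at $\Sigma_j(0)$. We call $\sE$ \emph{transverse} if its inner datum is transverse; the outer datum is then transverse too.
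\end{definition}

Given $\rho>0$ and widths $\mu_{j,\ell}>0$, consider the inequality
\begin{equation}\label{eq: main}
\int_{Q_R}\prod_{j=1}^k|E_{S_j}f_j|^{q_j}\le\fL\,\bC(\mu)\prod_{j=1}^k\|f_j\|_2^{q_j},\qquad \bC(\mu):=\prod_{j=1}^k\prod_{\ell=1}^{r_j}\mu_{j,\ell}^{m(j,\ell)q_j/2},
\end{equation}
for all $f_j\in L^2$ supported in $B(0,\rho)\cap\bigcap_\ell\cN_{\mu_{j,\ell}}M_{j,\ell}$. Here $\cN_\mu M$ is the $\mu$-neighbourhood of $M$.

\begin{theorem}[Beltran--Duncan--Hickman \cite{BDH}]\label{thm: BDH}
Let $\sE$ be a smooth transverse ensemble with $2\le k\le n$ and $q_j\le2$. If $\rho$ is sufficiently small, then \eqref{eq: main} holds with $\fL=C_\eps R^\eps$ for all $\eps>0$, $R\geq1$ and $0<\mu_{j,1}\le\dots\le\mu_{j,r_j}<1$.
\end{theorem}

Our main result is the following.

\begin{theorem}\label{thm: main}
Let $\sE$ be a transverse ensemble. There exist $\rho,C>0$, depending only on $\sE$, such that for all $R\geq100$ and all widths the inequality \eqref{eq: main} holds with
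\begin{enumerate}[a)]
\item $\fL=C(\log\log R)^C$, in every case;
\item $\fL=C$, if the inner datum is unsplit;
\item $\fL=C\big(\log\log(100/\mu_*)\big)^C$, if the outer datum is unsplit. Here $\mu_*$ is the minimum of $1$ and all the $\mu_{j,\ell}$.
\end{enumerate}
In cases b) and c) one may therefore replace $Q_R$ with $\R^n$.
\end{theorem}

A transverse datum consisting of lines is always unsplit, so we obtain the endpoint conjecture.

\begin{corollary}\label{cor: endpoint}
Let $2\le k\le n$. For $1\le j\le k$, let $S_j$ be a rotated graph over a ball of radius at most $1$ in $\R^{n-1}$ of a function of $C^2$ norm at most $M$. Suppose that $|v_1\wedge\dots\wedge v_k|\geq\nu>0$ whenever $v_j$ is a unit normal to $S_j$ for each $j$. Then
\[
\Big\|\prod_{j=1}^kE_{S_j}f_j\Big\|_{L^{2/(k-1)}(\R^n)}\le C(n,M,\nu)\prod_{j=1}^k\|f_j\|_2 .
\]
\end{corollary}

\begin{remark}
Some comments on the scope of Theorem~\ref{thm: main} are in order.\medskip

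\noindent a) For widths ordered as in Theorem~\ref{thm: BDH}, part b) is optimal up to the value of $C$. To see this, let $f_j$ be the indicator function of the permitted support and integrate over a small ball about the origin.\medskip

\noindent b) Every transverse datum with no critical subspace other than $\{0\}$ and possibly $\R^n$ is unsplit. This covers the simple data of \cite{BCCT1}. It also covers $(\bV,\lambda\bp)$ for any transverse $(\bV,\bp)$ and any $\lambda>1$.\medskip

\noindent c) We do not prove \eqref{eq: main} with $\fL=C$ for all transverse ensembles. For example, in the setting of \cite{Bej2} the $S_j$ are hypersurfaces, $q_j=\frac2{k-1}$ and the inner normal spaces are independent. If one of these spaces has dimension at least two, then every line in it is critical and part b) does not apply. Part c) does apply, and gives a global estimate at the endpoint exponent which is sharp up to a power of $\log\log(1/\mu_*)$.
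\end{remark}

\subsection{Proof sketch}
The usual passage from Kakeya to restriction estimates \cite{BCT,BBFL,BDH} applies a Kakeya inequality at each of about $\log\log R$ scales, and loses at least a constant each time. We apply a single Kakeya inequality, to more flexible objects. A \emph{sheet} is a set which at each scale $s\ge 1$ stays within $O(s^\gamma)$ of a plane of fixed direction, where $\gamma<1$. In \S\ref{sec: extension} we dominate $|E_Sf|^2$ by a positive combination of sheets of total mass $O(\|f\|_2^2)$. Such bounds can be summed over different manifolds. The factor $\bC(\mu)$ then follows from the slicing argument of \cite[\S1.4]{BDH}, whatever the size of the $q_j$.

To prove the Kakeya inequality for sheets we factorise a dual function into weights with bounded sums on sheets, as in \cite{Guth,CHV}. For planes parallel to $V$ one can use the weight $\det(D^2\psi|_V)$, where $\psi$ solves a Monge--Amp\`ere equation. This method is due to He and Jian \cite{HJ} and to Brazitikos and Carbery \cite{BC}, who treat $C^2$ fibres; it has roots in \cite{Barthe,Serre}. Sheets are much rougher, since their total curvature is unbounded. Some flatness is necessary, as the endpoint inequality fails for Lipschitz curves \cite[Proposition 3.1]{HJ}.

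We solve the Monge--Amp\`ere equation afresh in each box of a multiscale grid. By the stability of Brenier maps, the new solution can be taken close to the old one, so that the losses are summable as long as the averaged Hessian is well conditioned. If instead it has a large spectral gap, then either we gain a power of the scale, or the span of its small eigenvectors is almost critical. For unsplit data, the problem then separates into two problems of lower dimension. This costs a constant, but only a bounded number of times. The argument occupies \S\S\ref{sec: MA}--\ref{sec: recursion}.

General data are treated in \S\ref{sec: general}. There we confine the directions to caps of size $(\log\log R)^{-C}$, and combine optimal transport with the tight induction on scales of \cite{BBBCF}.

\subsection{Notational conventions}
We write $A\lesssim B$ for $A\le CB$. Constants may depend on the dimensions, the ensemble or datum, and other parameters which have been fixed. They never depend on $R$, the widths, the functions, the set $X$ or the level of a grid. We put $\langle x\rangle:=1+|x|$, write $\pi_V$ for orthogonal projection onto $V$, and write $B|_V$ for the restriction of a quadratic form, with $\det(B|_{\{0\}}):=1$. Throughout, $X$ is a finite $1$-separated set and $w(\Gamma):=\sum_{x\in\Gamma}w(x)$.

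\section{Kakeya--Brascamp--Lieb theory for sheets}\label{sec: KBL}

\subsection{Sheets}
Fix $0<\gamma<1$ and $A\geq1$.

\begin{definition}
For $V\le\R^n$, a \emph{$V$-sheet} is a set $\Gamma\subseteq X\subset\R^n$ such that
\[
\dist(x-\tilde x,V)\le A\langle x-\tilde x\rangle^\gamma\qquad\text{for all }x,\tilde x\in\Gamma.
\]
Given a set $\cV$ of subspaces and $g\colon X\to[0,\infty)$, let $\|g\|_{\cV}$ be the least value of $\sum_\Gamma a_\Gamma$ over all bounds $g\le\sum_\Gamma a_\Gamma1_\Gamma$ in which $a_\Gamma\geq0$ and each $\Gamma$ is a $V_\Gamma$-sheet for some $V_\Gamma\in\cV$.
\end{definition}

By linear programming duality,
\begin{equation}\label{eq: duality}
\|g\|_{\cV}=\max\Big\{\sum_Xwg: w\geq0,\ w(\Gamma)\le1\text{ for all $V$-sheets $\Gamma$ with }V\in\cV\Big\}.
\end{equation}
Singletons are sheets, so $\max_X g\le\|g\|_{\cV}\le\sum_Xg$. Two points of a $V$-sheet whose projections to $V$ are $O(1)$ apart are themselves $O(1)$ apart. Hence a $V$-sheet has $O(s^{\dim V})$ points in any cube of side $s\geq1$.

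\begin{theorem}\label{thm: Kakeya}
Let $(\bV^\circ,\bp)$ be a transverse datum. There are neighbourhoods $\cV_j$ of $V_j^\circ$ in the Grassmannian, independent of $\gamma$ and $A$, such that
\begin{equation}\label{eq: Kakeya}
\sum_{X}\prod_{j=1}^kg_j^{p_j}\lesssim(\log\log R)^C\prod_{j=1}^k\|g_j\|_{\cV_j}^{p_j}
\end{equation}
for all $R\geq100$, $X\subset Q_R$ and $g_j\colon X\to[0,\infty)$. If the datum is unsplit, then the factor $(\log\log R)^C$ can be omitted.
\end{theorem}

\subsection{Reduction to balanced data}\label{subsec: balanced}
Let $P:=\sum_j p_j$. Taking $F=\R^n$ in \eqref{eq: transverse} shows that $P\geq1$, and that $P=1$ forces every $V_j$ to be $\{0\}$. In that case sheets have $O(1)$ points and \eqref{eq: Kakeya} is H\"older's inequality. So suppose $P>1$ and put $c_j:=p_j/(P-1)$. With $|\bc|:=\sum_jc_j$ we have $p_j=c_j/(|\bc|-1)$, and \eqref{eq: transverse} becomes
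\begin{equation}\label{eq: balanced}
\operatorname{def}(F):=\dim F-\sum_jc_j\dim(V_j\cap F)\geq0\qquad\text{for all }F.
\end{equation}
The critical subspaces are the zeros of $\operatorname{def}$. In any dimension $d$, we call a tuple $\bV$ of subspaces of $\R^d$ with weights $c_j>0$ \emph{balanced} if \eqref{eq: balanced} holds and $\sum_jc_j\dim V_j=d$. We use the words critical and unsplit for such tuples as before.

It suffices to prove Theorem~\ref{thm: Kakeya} for balanced data. Indeed, suppose that $t:=\operatorname{def}(\R^n)>0$. Since
\[
\operatorname{def}(F+F')+\operatorname{def}(F\cap F')\le\operatorname{def}(F)+\operatorname{def}(F'),
\]
there is a largest critical subspace $F^*\ne\R^n$. Adjoin to the datum $M$ lines in general position, none contained in $F^*$, each with weight $t/M$. A proper subspace contains at most $n-1$ of these lines, and contains none if it is critical. As $\operatorname{def}$ takes finitely many values, for large $M$ the enlarged datum is balanced and has the same proper critical subspaces. In particular, it is unsplit if the original datum is.

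Apply \eqref{eq: Kakeya} for the enlarged datum, using $g:=\prod_{j\le k}g_j^{p_j}$ for each new index. The summand on the left is again $g$. Since $\|g\|_{\cV}\le\sum_Xg$, we obtain
\[
\Big(\sum_Xg\Big)^{|\bc|+t-1}\lesssim(\log\log R)^C\Big(\sum_Xg\Big)^t\prod_{j\le k}\|g_j\|_{\cV_j}^{c_j},
\]
with no logarithm in the unsplit case. This rearranges to the required bound.

\subsection{Determinant inequalities}
When tuples vary, the dimensions and weights are always kept fixed. For a positive definite $d\times d$ matrix $B$, put
\[
\Phi(\bV,B):=\frac{\prod_j\det(B|_{V_j})^{c_j}}{\det B},\qquad\Delta(\bV):=\inf_B\Phi(\bV,B).
\]

\begin{lemma}\label{lem: det}
On some neighbourhood of any balanced tuple, $\Delta$ is H\"older continuous and $\Delta\gtrsim1$. For $\bV$ in this neighbourhood and small $\eps>0$, there is $B$ with $\|B^{\pm1}\|\le\eps^{-C}$ and $\Phi(\bV,B)\le(1+\eps)\Delta(\bV)$.
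\end{lemma}

\begin{proof}
Discard the zero subspaces, and let $\mathrm{BL}$ be the Brascamp--Lieb constant of the projections $\pi_j\colon\R^d\to V_j$ with exponents $c_j$. Lieb's theorem \cite{Lieb} says that $\mathrm{BL}^{-2}$ is the infimum of
\[
\Psi:=\frac{\det M}{\prod_j(\det A_j)^{c_j}},\qquad M:=\sum_jc_j\pi_j^*A_j\pi_j,
\]
over positive definite $A_j$ on $V_j$. Given $B$, the choice $A_j=(B|_{V_j})^{-1}$ yields $\tr(MB)=d$, so $\Psi\le\Phi(\bV,B)$ by the arithmetic--geometric mean inequality. Given the $A_j$, the choice $B=M^{-1}$ yields $\sum_jc_j\tr(A_jB|_{V_j})=d$, so $\Phi(\bV,B)\le\Psi$ in the same way. Thus $\Delta=\mathrm{BL}^{-2}$.

Since $\dim\pi_jF^\perp=\dim V_j-\dim(V_j\cap F)$, the criterion of \cite{BCCT1} shows that $\mathrm{BL}<\infty$ for balanced tuples. By \cite[Corollary 1.4 and \S5]{BBBCF}, near such a tuple $\mathrm{BL}$ is H\"older continuous, and the infimum of $\Psi$ is attained up to a factor $1+\eps$ with $\|A_j^{\pm1}\|\le\eps^{-C}$. As the $V_j$ span $\R^d$, the matrix $B=M^{-1}$ obeys bounds of the same form.
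\end{proof}

\begin{lemma}\label{lem: open}
The balanced unsplit tuples form an open set.
\end{lemma}

\begin{proof}
Suppose $\bV$ is balanced and unsplit, and is the limit of tuples $\bV^i$ which are not. Then there are $F^i$ with $\sum_jc_j\dim(V_j^i\cap F^i)\geq\dim F^i$, where either the inequality is strict or some $V_j^i\cap F^i$ differs from both $\{0\}$ and $V_j^i$. Passing to a subsequence, all these dimensions are constant and $F^i\to F$. Then $\dim(V_j\cap F)\geq\dim(V_j^i\cap F^i)$ for every $j$. By \eqref{eq: balanced}, equality holds throughout and $F$ is critical for $\bV$. This excludes both alternatives.
\end{proof}

The next lemma is the only place where the unsplit hypothesis is exploited.

\begin{lemma}\label{lem: gap}
Let $\cK$ be a compact set of balanced unsplit tuples of non-zero subspaces of $\R^d$. There exist $\alpha>0$ and a finite list of compact sets of balanced unsplit tuples in dimensions less than $d$ with the following property.

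Suppose two consecutive eigenvalues of a positive definite matrix $B$ have ratio at least $K$, where $K$ is sufficiently large. Let $F$ be the span of the eigenvectors below this gap, and put $\beta:=K^{-1/4}$. Then each $\bV\in\cK$ either satisfies $\Phi(\bV,B)\gtrsim K^\alpha$, or is \emph{$\beta$-adapted to $F$}, in the sense that for some set of indices $J$:
\begin{enumerate}[i)]
\item $|\pi_{F^\perp}v|\le\beta|v|$ on $V_j$ for $j\in J$, and $|\pi_{F^\perp}v|\geq\alpha|v|$ on $V_j$ for $j\notin J$;
\item in any orthonormal coordinates on $F$ and $F^\perp$, the tuples $(\pi_FV_j)_{j\in J}$ and $(\pi_{F^\perp}V_j)_{j\notin J}$, with weights $c_j$, belong to sets in the list.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $i_j$ be the number of singular values of $\pi_{F^\perp}|_{V_j}$ which exceed $\beta$. Put $t:=K^{-1/2}$, and let $B'$ equal $B$ on $F$ and $tB$ on $F^\perp$. If $|\pi_{F^\perp}v|\geq\beta|v|$, then $B(\pi_Fv,\pi_Fv)\le tB(\pi_{F^\perp}v,\pi_{F^\perp}v)$. Thus $B'\le2tB$ on an $i_j$-dimensional subspace of $V_j$, while $B'\le B$ everywhere. The min--max principle gives $\det(B'|_{V_j})\le(2t)^{i_j}\det(B|_{V_j})$. By Lemma~\ref{lem: det},
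\[
1\lesssim\Phi(\bV,B')\lesssim t^{\sum_jc_ji_j-\dim F^\perp}\Phi(\bV,B).
\]
The exponent takes finitely many values. If it is positive, we obtain the first alternative.

Otherwise $\sum_jc_j(\dim V_j-i_j)\geq\dim F$. In a basis of $V_j$ consisting of singular vectors, replace those with singular value at most $\beta$ by their projections to $F$, and call the new span $\tilde V_j$. By Lemma~\ref{lem: open}, for large $K$ the tuple $\tilde\bV$ lies in a fixed compact neighbourhood $\cK^+$ of $\cK$ consisting of balanced unsplit tuples. Since $\dim(\tilde V_j\cap F)=\dim V_j-i_j$, the space $F$ is critical for $\tilde\bV$. Hence each $i_j$ is $0$ or $\dim V_j$. With $J:=\{j:i_j=0\}$, we have $\tilde V_j=\pi_FV_j$ for $j\in J$ and $\tilde V_j=V_j$ otherwise.

For fixed $J$, consider all pairs $(\tilde\bV,F)$ with $\tilde\bV\in\cK^+$, $\dim F=\sum_{j\in J}c_j\dim V_j$ and $\tilde V_j\subseteq F$ for $j\in J$. They form a compact set, on which \eqref{eq: balanced} forces $\tilde V_j\cap F=\{0\}$ for $j\notin J$. This proves i) for small $\alpha$, and shows that the tuples in ii) range over compact sets. Those tuples are balanced and unsplit: for the first, test $\tilde\bV$ on subspaces of $F$, and for the second, test it on subspaces containing $F$.
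\end{proof}

\subsection{Random grids}\label{subsec: grids}
We use good points in the manner of Nazarov, Treil and Volberg \cite{NTV}. Let $[s]$ be the largest power of two not exceeding $s$. Assign an exponent $a_\iota>0$ to each coordinate $x_\iota$. Fix $0<\delta\le 1/2$ and $0<\tau<\min_\iota a_\iota$, let $s_0$ be a sufficiently large power of two, and put $s_{i+1}:=[s_i^{1+\delta}]$. Then
\[
s_i^{1-\delta}\le s_{i-1}\le s_i^{1-\delta/2}.
\]
Choose $N\geq2$ with $s_N^{a_\iota-\tau}>\diam X$ for all $\iota$. Translate the dyadic intervals on the $\iota$th axis by a uniformly random element of $[0,[s_N^{a_\iota}])$. A \emph{box of level $i$} is a product of such intervals, of lengths $[s_i^{a_\iota}]$.

A point of $X$ is \emph{good} if, for all $\iota$ and $0\le i\le N$, its $\iota$th coordinate is at least $s_i^{-\tau}[s_i^{a_\iota}]$ from the endpoints of its level $i$ interval. Let $G$ be the set of good points. For large $s_0$, each point is good with probability at least $1/2$. For $x,\tilde x\in G$,
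\begin{equation}\label{eq: good}
|x_\iota-\tilde x_\iota|<s_i^{a_\iota-\tau}\quad\Longrightarrow\quad\text{$x_\iota$ and $\tilde x_\iota$ lie in the same level $i$ interval.}
\end{equation}
In particular, $G$ lies in one box of level $N$.

Suppose that for each of the finitely many possible sets $G$ we have functions $w_j\geq0$, vanishing off $G$, with $\prod_jw_j^{c_j}\geq\omega$ on $G$. By H\"older's inequality, their expectations satisfy
\begin{equation}\label{eq: averaging}
\prod_j(\mathbb Ew_j)^{c_j}\geq2^{-|\bc|}\omega\qquad\text{on all of }X.
\end{equation}

\section{Fourier extension and sheets}\label{sec: extension}

\subsection{Domination by sheets}
In this section $\gamma=3/4$. Write $x=(y,t)\in\R^{d}\times\R^{n-d}$.

\begin{proposition}\label{prop: domination}
Let $\Omega\subset\R^d$ be a ball of radius at most $1$, and let $\varphi\colon\Omega\to\R^{n-d}$ be $C^2$ with $|D\varphi|,|D^2\varphi|\le M$. Suppose $\cV$ contains all normal spaces to the graph of $\varphi$, and put
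\[
\cE f(y,t):=\int_\Omega e^{i(y\cdot\xi+t\cdot\varphi(\xi))}f(\xi)\,\ud\xi .
\]
Then $\||\cE f|^2\|_{\cV}\le C\|f\|_2^2$ for every $X$, where $A$ and $C$ depend only on $n$ and $M$.
\end{proposition}

By \eqref{eq: duality}, this is a Mizohata--Takeuchi inequality in which sheets replace straight tubes. For straight tubes the inequality is false \cite{Cairo}.

\begin{proof}
We may assume that $\Omega$ is centred at $0$, that $\varphi(0)=0$ and that $\|f\|_2=1$. Let $w$ be as in \eqref{eq: duality}. Take a grid in the $t$ variables only, with all exponents $1$ and $\delta=\tau=1/20$, such that $G$ carries at least half of $\sum_Xw|\cE f|^2$. (If $d=n$, there is one cube at each level.) Let $t_T$ be the centre of a cube $T$. For $u=u(T,y)\geq0$ put
\[
I_i(u,g):=\sum_{T\text{ of level }i}\int u(T,y)|\cE g(y,t_T)|^2\,\ud y .
\]
We shall construct weights $u_i$, and functions $g_i$ of norm one with decreasing supports, such that
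\begin{equation}\label{eq: chain}
\sum_Gw|\cE f|^2\lesssim I_0(u_0,g_0),\qquad I_i(u_i,g_i)\le(1+Cs_i^{-1/10})I_{i+1}(u_{i+1},g_{i+1}).
\end{equation}

\noindent\underline{The first scale.} Let $u_0(T,y)$ be the sum of $w$ over the good points $(y',t')$ with $t'\in T$ and $|y'-y|<1$. For such a point, Taylor's series gives
\[
|\cE f(y',t')|\le\sum_\alpha\frac{C^{|\alpha|}}{\alpha!}|\cE(\zeta^\alpha f)(y,t_T)|,\qquad\zeta(\xi):=(\xi,\varphi(\xi)).
\]
Since $\zeta$ is bounded, Minkowski's inequality shows that the first bound in \eqref{eq: chain} holds with $g_0$ a multiple of some $\zeta^\alpha f$.\medskip

\noindent\underline{Frequency localisation.} Given $u_i$ and $g_i$, put
\[
\beta:=s_i^{-3/5},\qquad u_i^+(T,y):=\max_{|h|<s_i^{2/3}}u_i(T,y+h).
\]
All our weights take finitely many values, so the maximum exists. Fix a real even $\chi\in C_c^\infty(B(0,1))$ with $\|\chi\|_2=1$, and let $g^\xi:=\beta^{-d/2}\chi((\cdot-\xi)/\beta)g_i$. Then $\int\|g^\xi\|_2^2\,\ud\xi=1$. By Plancherel's theorem in $\xi$, the function $\int|\cE g^\xi(\cdot,t)|^2\,\ud\xi$ is the convolution of $|\cE g_i(\cdot,t)|^2$ with a fixed Schwartz probability density dilated to scale $\beta^{-1}$. This density has mass $O(s_i^{-1})$ outside $B(0,s_i^{2/3})$. Hence some normalised $g^\xi$, which we call $g$, satisfies
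\[
I_i(u_i,g_i)\le(1+Cs_i^{-1})I_i(u_i^+,g).
\]
Choose $\xi_i\in\Omega$ with $\supp g\subseteq B(\xi_i,2\beta)$.\medskip

\noindent\underline{Propagation.} Put $D_i:=D\varphi(\xi_i)^\top$ and $e(\xi):=\varphi(\xi)-\varphi(\xi_i)-D\varphi(\xi_i)(\xi-\xi_i)$, so that $|e|\lesssim\beta^2$ on $\supp g$. Let $T\subseteq T'$ be cubes of levels $i$ and $i+1$. Expanding the part of the exponential which involves $(t_T-t_{T'})\cdot e(\xi)$ in a power series gives
\[
|\cE g(y,t_T)|\le\sum_\alpha\frac{s_{i+1}^{|\alpha|}}{\alpha!}\big|\cE(e^\alpha g)\big(y+D_i(t_T-t_{T'}),t_{T'}\big)\big|.
\]
Define
\[
u_{i+1}(T',y):=\sum_{T\subseteq T'}u_i^+\big(T,y-D_i(t_T-t_{T'})\big).
\]
By Minkowski's inequality,
\[
I_i(u_i^+,g)^{1/2}\le\sum_\alpha\frac{s_{i+1}^{|\alpha|}}{\alpha!}I_{i+1}(u_{i+1},e^\alpha g)^{1/2}.
\]
As $s_{i+1}\beta^2\le s_i^{-1/10}$, we have $\sum_\alpha s_{i+1}^{|\alpha|}\|e^\alpha g\|_2/\alpha!\le1+Cs_i^{-1/10}$. So the second bound in \eqref{eq: chain} holds with $g_{i+1}$ a multiple of some $e^\alpha g$.\medskip

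\noindent\underline{The last scale.} Only one cube $T_N$ contributes at level $N$. By \eqref{eq: chain} and Plancherel's theorem, it remains to show that $u_N(T_N,y)\le1$ for every $y$. Unravelling the definitions, there are vectors $h(T)$, with $|h(T)|<s_i^{2/3}$ at level $i$, such that $u_N(T_N,y)=w(\Gamma)$ for the following set $\Gamma$. It consists of the good points $(y',t')$ for which
\[
\Big|y'-y+\sum_{i<N}\big(D_i(t_{T_i}-t_{T_{i+1}})-h(T_i)\big)\Big|<1,
\]
where $T_i$ is the level $i$ cube containing $t'$.

Choose $\xi_*\in\Omega\cap\supp g_N$ and put $D:=D\varphi(\xi_*)^\top$, so that $|D-D_i|\lesssim s_i^{-3/5}$. On $\Gamma$ we then have
\[
y'+Dt'=y+Dt_{T_N}+\sum_{i<N}\tilde h(T_i)+O(1),
\]
where $\tilde h(T_i)$ depends only on $T_i$ and $|\tilde h(T_i)|\lesssim s_i^{2/3}$. Take two points of $\Gamma$, and let $i$ be the largest level at which their cubes differ. Their values of $y'+Dt'$ differ by $O(s_i^{2/3})$, while by \eqref{eq: good} the points are at least $s_i^{19/20}$ apart. If there is no such level, the values differ by $O(1)$. Thus $\Gamma$ is a $V$-sheet for $V=\{(y',t'):y'+Dt'=0\}$, which is the normal space at $\xi_*$. Therefore $w(\Gamma)\le1$.
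\end{proof}

\subsection{Slicing}

\begin{lemma}\label{lem: slicing}
Let $(S,(M_\ell)_{\ell=1}^r)$ be a nested family, put $m_\ell:=\dim M_{\ell-1}-\dim M_\ell$, and let $\cV$ be a neighbourhood of the normal space to $\Sigma(M_r)$ at $\Sigma(0)$. If $\rho$ is small and $A$ is large, then
\[
\big\||E_Sf(\cdot+h)|^2\big\|_{\cV}\lesssim\prod_{\ell=1}^r\mu_\ell^{m_\ell}\,\|f\|_2^2
\]
for all $X$, $h\in\R^n$, $\mu_\ell>0$ and $f$ supported in $B(0,\rho)\cap\bigcap_\ell\cN_{\mu_\ell}M_\ell$.
\end{lemma}

\begin{proof}
Modulating $f$, we may take $h=0$. By repeated use of the inverse function theorem, there are $C^2$ coordinates $(u,v_1,\dots,v_r)$ near $0$, with $v_\ell\in\R^{m_\ell}$, in which $M_\ell=\{v_1=\dots=v_\ell=0\}$. On $\supp f$ we have $|v_\ell|\lesssim\min\{\rho,\mu_\ell\}$. So $v=(v_\ell)$ ranges over a set $Z$ of measure $O(\prod_\ell\mu_\ell^{m_\ell})$.

For small $\rho$ and each $v\in Z$, the image under $\Sigma$ of the slice with this value of $v$ is, near $\Sigma(0)$, a graph over a fixed small ball in the tangent space to $\Sigma(M_r)$. These graphs have uniformly bounded $C^2$ norms and normal spaces in $\cV$. Changing variables, $E_Sf=\int_Z\cE_vf_v\,\ud v$, where the $\cE_v$ are the operators of these graphs and $\int_Z\|f_v\|_2^2\,\ud v\lesssim\|f\|_2^2$. By Cauchy--Schwarz,
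\[
|E_Sf|^2\le|Z|\int_Z|\cE_vf_v|^2\,\ud v .
\]
Now apply \eqref{eq: duality} and Proposition~\ref{prop: domination}.
\end{proof}

\subsection{Deduction of the main result}
We assume Theorem~\ref{thm: Kakeya}, which is proved in the remaining sections.

\begin{proof}[Proof (of Theorem~\ref{thm: main})]
Apply Theorem~\ref{thm: Kakeya} for the inner datum with $X=\Z^n\cap Q_{R+1}$ and $g_j=|E_{S_j}f_j(\cdot+h)|^2$. Use Lemma~\ref{lem: slicing} and integrate over $h\in[0,1)^n$. This proves a) and b).

For c), let $s$ be an integer comparable to a large constant times $1/\mu_*$, and put $Q(l):=s(l+[0,1)^n)$ for $l\in\Z^n$. Fix a Schwartz function $\phi$ with $|\phi|\geq1$ on $[0,1]^n$ and Fourier support in the unit ball. The function $u_{j,l}:=\phi(\cdot/s-l)E_{S_j}f_j$ lies in $L^2(\R^n)$. Its Fourier support is close to $\Sigma_j(0)$, lies within $1/s$ of $S_j$, and lies within $O(\mu_{j,\ell})$ of $\Sigma_j(M_{j,\ell})$.

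Apply a) on $Q(l)$ to the nested families $\R^n\supseteq S_j\supseteq\Sigma_j(M_{j,1})\supseteq\cdots$, which have the same inner datum. With $\kappa_j:=n-\dim S_j$, this gives
\[
\int_{Q(l)}\prod_j|E_{S_j}f_j|^{q_j}\lesssim(\log\log s)^C\bC(\mu)\prod_jg_j(l)^{p_j},\qquad g_j(l):=s^{-\kappa_j}\|u_{j,l}\|_2^2 .
\]
Let $\cV_j$ be the neighbourhoods supplied by Theorem~\ref{thm: Kakeya} for the outer datum, which is unsplit. It suffices to show that $\|g_j\|_{\cV_j}\lesssim\|f_j\|_2^2$ on every finite subset of $\Z^n$.

By the decay of $\phi$, the function $g_j$ is at most a constant times an average over $h\in\R^n$ of the functions
\[
l\mapsto s^{-\kappa_j}\sum_{x\in\Z^n\cap Q(l)}|E_{S_j}f_j(x+h)|^2 .
\]
Lemma~\ref{lem: slicing} with $r=0$ dominates the summand by sheets of total mass $O(\|f_j\|_2^2)$. Each sheet has $O(s^{\kappa_j})$ points in $Q(l)$. The indices $l$ for which it meets $Q(l)$ form a sheet with the same direction and constant $O(A)$. The required bound follows.
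\end{proof}

\begin{proof}[Proof (of Corollary~\ref{cor: endpoint})]
Here $p_j=\frac1{k-1}$ and $c_j=1$, so any $k$ independent lines form an unsplit transverse datum. The tuples of lines with $|v_1\wedge\dots\wedge v_k|\geq\nu$ form a compact set, which is covered by finitely many of the neighbourhoods $\prod_j\cV_j$ from Theorem~\ref{thm: Kakeya}. We may therefore cut each $S_j$ into $O_{n,M,\nu}(1)$ pieces so that the normals of any tuple of pieces lie in one such neighbourhood. For each tuple of pieces, combine Proposition~\ref{prop: domination} and Theorem~\ref{thm: Kakeya} as above.
\end{proof}

\section{Monge--Amp\`ere preliminaries}\label{sec: MA}

Let $\psi$ be a convex function on a cube in $\R^d$, or on $\R^d$, and let $L$ be a translate of a subspace $V$ of dimension $\kappa\geq1$. We write $M_L\psi$ for the Monge--Amp\`ere measure of $\psi|_L$, regarded as a measure on the interior of the domain of $\psi$. Thus $M_L\psi(U)$ is the $\kappa$-dimensional measure of the set of subgradients of $\psi|_L$ at points of $U\cap L$. When $L=\R^d$ we write $M\psi$.

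This measure is unchanged by adding affine functions to $\psi$, and is weakly continuous under locally uniform convergence. It has density $\det(D^2\psi|_V)$ if $\psi$ is smooth, and mass $O(\Lambda^\kappa)$ if $\psi$ is $\Lambda$-Lipschitz: see \cite{Figalli}. In general, the density of its absolutely continuous part is the determinant of the Alexandrov Hessian of $\psi|_L$ \cite[\S4]{McCann}. All constants in this section depend only on $d$.

Fix an even probability density $\vartheta\in C_c^\infty(\R^d)$ which is positive on $[-3,3]^d$, and put $\vartheta_s:=s^{-d}\vartheta(\cdot/s)$. The distribution $D^2\psi$ is a positive semidefinite matrix-valued measure. For a cube $Y$ of side $s$ we define
\[
B_Y\psi:=s^{1-d}D^2\psi(3Y).
\]

\begin{lemma}\label{lem: Hessian}
Let $\psi$ be convex on $\R^d$, let $Y$ be a cube of side $s$, and put $B:=B_Y\psi$.
\begin{enumerate}[i)]
\item If $M\psi\geq ms^{-d}1_Y\,\ud y$, then $\det B\geq m$.
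\item For some affine function $l$, the function $\psi-l$ is $C\|B\|$-Lipschitz on $2Y$.
\item If $\dist(L,Y)\le s/2$, then $\det(B|_V)\lesssim M_L(\psi*\vartheta_s)(3Y)$.
\end{enumerate}
\end{lemma}

\begin{proof}
i) The Alexandrov Hessian has determinant at least $ms^{-d}$ almost everywhere on $Y$. It is dominated by $D^2\psi$, and $\det^{1/d}$ is concave and increasing.

ii) Two applications of the Poincar\'e inequality give $l$ with $\int_{3Y}|\psi-l|\lesssim s^{d+1}\|B\|$. The claim is then the interior gradient estimate for convex functions \cite[\S6.3]{EG}.

iii) On $3Y$ we have $D^2(\psi*\vartheta_s)\gtrsim s^{-1}B$, and $L\cap3Y$ has measure $\gtrsim s^\kappa$.
\end{proof}

\begin{lemma}\label{lem: comparison}
Let $\phi$ and $\psi$ be convex and $\Lambda$-Lipschitz on a cube $Y$ of side $s$, and let $\chi\in C_c^\infty(\inter Y)$. Then
\[
\Big|\int\chi\,\ud M_L\phi-\int\chi\,\ud M_L\psi\Big|\lesssim s\Lambda^{\kappa-1}\|D^2\chi\|_\infty\|\phi-\psi\|_{L^\infty(Y)}.
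\]
\end{lemma}

\begin{proof}
We may assume that the functions are smooth. Work on $L$ and put $\psi_t:=(1-t)\psi+t\phi$. The cofactor matrix of a Hessian is divergence free, so
\[
\frac{\ud}{\ud t}\int\chi\det D^2\psi_t=\int(\phi-\psi)\tr\big(\cof(D^2\psi_t)D^2\chi\big).
\]
Moreover, $\tr\cof(D^2\psi_t)\le s\Lambda^{-1}\det(D^2\psi_t+s^{-1}\Lambda I)$. The last matrix is the Hessian of a convex $O(\Lambda)$-Lipschitz function on $L\cap Y$, so its determinant has integral $O(\Lambda^\kappa)$.
\end{proof}

The next lemma says that the fine structure of a Monge--Amp\`ere measure can be changed at little cost.

\begin{lemma}\label{lem: refine}
There exists $\theta=\theta(d)\in(0,1]$ such that the following holds. Let $\nu$ be a finite absolutely continuous measure on a cube $Y$ of side $s$.
\begin{enumerate}[i)]
\item We have $\nu=M\phi$ for some convex $C\nu(Y)^{1/d}$-Lipschitz function $\phi$ on $\R^d$.
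\item Partition $Y$ into cubes $Y'$ of side $hs$. Suppose $\psi$ is convex and $\Lambda$-Lipschitz on $Y$, and that $\nu(Y')\le M\psi(\inter Y')$ for each $Y'$. Then there is a convex $\Lambda$-Lipschitz function $\phi$ on $\R^d$ with
\[
M\phi\geq\nu\qquad\text{and}\qquad\|\phi-\psi\|_{L^\infty(Y)}\lesssim h^\theta s\Lambda.
\]
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\Omega$ be a closed ball about $0$ and $\sigma'$ a measure on $\overline Y$ of mass $|\Omega|$. By Brenier's theorem \cite{Brenier}, there is a convex $u'$ on $\Omega$ whose gradient pushes Lebesgue measure forward to $\sigma'$. The function
\begin{equation}\label{eq: Legendre}
\phi(y):=\max_{\xi\in\Omega}\big(\xi\cdot y-u'(\xi)\big)
\end{equation}
satisfies $M\phi=\sigma'$, and its Lipschitz constant is at most the radius of $\Omega$. This proves i).

For ii), rescale so that $Y=[0,1]^d$ and $\Lambda=1$, and let $\Omega$ be the unit ball. Put $u(\xi):=\max_{y\in Y}(\xi\cdot y-\psi(y))$. On $Y$, the function $\psi$ is given by \eqref{eq: Legendre} with $u$ in place of $u'$. The push-forward $\sigma$ of Lebesgue measure on $\Omega$ by $\nabla u$ agrees with $M\psi$ on $\inter Y$. From each $\inter Y'$, remove a part of $\sigma$ of mass $\nu(Y')$ and replace it with $\nu|_{Y'}$. The resulting measure $\sigma'$ satisfies $\sigma'\geq\nu$, and the Wasserstein distance $W_1(\sigma,\sigma')$ is $O(h)$.

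Delalande and M\'erigot \cite[Theorem 4.2]{DM} proved that the Brenier map from the uniform measure on a convex body, to a target supported in a fixed compact set, is $\frac16$-H\"older continuous from $W_1$ to $L^2$. Hence $\|\nabla u'-\nabla u\|_{L^2(\Omega)}\lesssim h^{1/6}$. After adding a constant to $u'$, the Poincar\'e inequality gives the same bound for $\|u'-u\|_{L^2(\Omega)}$. Both functions are $O(1)$-Lipschitz, so $\|u'-u\|_\infty\lesssim h^\theta$ with $\theta=\frac1{3(d+2)}$. Now define $\phi$ by \eqref{eq: Legendre}.
\end{proof}

\section{The recursive scheme}\label{sec: recursion}

In this section we prove Theorem~\ref{thm: Kakeya} for unsplit data.

\subsection{A reformulation}
In order to induct on the dimension, we allow auxiliary variables. Let $X\subset\R^d\times\R^e$, with $d\geq1$ and $e\geq0$, and write $x=(y,z)$. Fix exponents $0<\gamma_\iota\le1$ and put $\|z\|:=\max_\iota|z_\iota|^{1/\gamma_\iota}$. For $V\le\R^d$, a \emph{$V$-sheet} is now a subset of $X$ on which
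\[
\dist(y-\tilde y,V)\le A\langle y-\tilde y\rangle^\gamma\qquad\text{and}\qquad\|z-\tilde z\|\le A\langle y-\tilde y\rangle .
\]
For $0<\eta\le1$, an \emph{$\eta$-graph} is a subset of $X$ on which
\[
\|z-\tilde z\|\le|y-\tilde y|^{1+\eta}.
\]
For $\omega\colon X\to[0,\infty)$, let $[\omega]_\eta$ be the largest sum of $\omega$ over an $\eta$-graph. When $e=0$, sheets have their previous meaning and $[\omega]_\eta=\omega(X)$.

A \emph{weight} is a function $w(x,V)\geq0$ of a point $x$ and a non-zero subspace $V\le\R^d$. We say that it \emph{dominates $\omega$ for $\bV$} if $\prod_jw(x,V_j)^{c_j}\geq\omega(x)$ at every point where it is defined.

\begin{proposition}\label{prop: weights}
Let $\cK$ be a compact set of balanced unsplit tuples of non-zero subspaces of $\R^d$, and let $0<\eta\le1$. For every $X$ and $\omega$ there is a weight $w$ on $X$ which dominates $\omega$ for all $\bV\in\cK$ and satisfies
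\[
w(\Gamma,V)\lesssim[\omega]_\eta^{\dim V/d}\qquad\text{for all $V$ and all $V$-sheets }\Gamma .
\]
The implicit constant depends only on $d$, $e$, $\cK$, $\eta$, $\gamma$, $A$ and the $\gamma_\iota$.
\end{proposition}

\begin{proof}[Proof (of Theorem~\ref{thm: Kakeya} for unsplit data)]
By \S\ref{subsec: balanced} we may assume that the datum is balanced. By Lemma~\ref{lem: open}, there are compact neighbourhoods $\cV_j$ whose product consists of balanced unsplit tuples. Put $g:=\prod_jg_j^{p_j}$ and $I:=g(X)$, which we may assume to be positive. Apply Proposition~\ref{prop: weights} with $e=0$ and $\omega=g/I$, omitting the indices with $V_j^\circ=\{0\}$. Set $w_j:=1$ for those indices and $w_j:=\inf_{V\in\cV_j}w(\cdot,V)$ for the others. Then $\sum_Xw_jg_j\lesssim\|g_j\|_{\cV_j}$ and
\begin{equation}\label{eq: factorised}
g^{|\bc|}=I\omega\prod_jg_j^{c_j}\le I\prod_j(w_jg_j)^{c_j}.
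\end{equation}
Take the power $1/|\bc|$, sum over $X$ and use H\"older's inequality. This gives $I^{|\bc|-1}\lesssim\prod_j\|g_j\|_{\cV_j}^{c_j}$, as required.
\end{proof}

We prove Proposition~\ref{prop: weights} by induction on $d$. Fix $d$ and $\cK$, and assume the proposition in all lower dimensions, for all values of the other parameters. Nothing is assumed if $d=1$. We discard the points where $\omega$ vanishes. Whenever a grid has been fixed, we write
\[
\fm(W):=[\omega1_{G\cap W}]_\eta .
\]

\subsection{Separating the variables}
Split $y=(y',y'')$ into two non-empty groups of coordinates, and fix $0<\gamma'<1$. This creates two settings of lower dimension. In the \emph{first}, the main variable is $y'$ and the auxiliary variable is $(y'',z)$, the coordinates of $y''$ having exponent $\gamma'$. In the \emph{second}, the main variable is $y''$ and the auxiliary variable is $(y',z)$, the coordinates of $y'$ having exponent $1$. We denote the corresponding graph norms by $[\,\cdot\,]'$ and $[\,\cdot\,]''$. The following factorisation comes from the chain rule for conditional probabilities, with the digits of $y'$ and $y''$ revealed alternately.

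\begin{lemma}\label{lem: factor}
There exists $\eta'>0$ such that, whenever $[\omega]_\eta\le1$, we have $\omega\le\omega'\omega''$ for some $\omega',\omega''\geq0$ with $[\omega']'_{\eta'}\lesssim1$ and $[\omega'']''_{\eta'}\lesssim1$.
\end{lemma}

\begin{proof}
Choose $\sigma>0$ with $(1+\sigma)\gamma'<1$ and $2\sigma<\eta$. Take a grid with exponents $1+\sigma$ for $y'$, $1$ for $y''$ and $(1+2\sigma)\gamma_\iota$ for $z_\iota$. Write its boxes as $Y'\times Y''\times Z$. If $\delta$, $\tau$ and $\eta'$ are small and $s_0$ is large, then \eqref{eq: good} has the following consequences for $1\le i\le N$.
\begin{enumerate}[a)]
\item The union of $\eta$-graphs in $G$, lying in distinct level $i-1$ boxes with a common factor $Z$, is an $\eta$-graph. Indeed, points from different boxes satisfy $|y-\tilde y|\geq s_{i-1}^{1-\tau}$ and $\|z-\tilde z\|\le s_{i-1}^{1+2\sigma}$.
\item The good points of an $\eta'$-graph of the first setting which lie in one level $i$ box have the same factors $Y''$ and $Z$ at level $i-1$. Indeed, their $y''$ coordinates differ by $O(s_i^{(1+\sigma)(1+\eta')\gamma'})$, and their $z_\iota$ coordinates by $O(s_i^{(1+\sigma)(1+\eta')\gamma_\iota})$.
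\item The good points of an $\eta'$-graph of the second setting which lie in one level $i$ box have the same factors $Y'$ and $Z$ at level $i-1$. Here the differences are $O(s_i^{1+\eta'})$ and $O(s_i^{(1+\eta')\gamma_\iota})$.
\end{enumerate}
For $x\in G$, let $W_i=Y_i'\times Y_i''\times Z_i$ be its level $i$ box and put
\[
n_i(x):=\sum_{Y'\subseteq Y_i'}\fm(Y'\times Y_{i-1}''\times Z_{i-1}),
\]
the sum being over cubes of level $i-1$. This depends only on $W_{i-1}$. Define
\[
\omega'(x):=\prod_{i=1}^N\frac{\fm(W_{i-1})}{n_i(x)},\qquad\omega''(x):=\prod_{i=1}^N\frac{n_i(x)}{\fm(W_i)},
\]
and let both functions vanish off $G$. On $G$ we have $\omega'\omega''=\fm(W_0)/\fm(W_N)\geq\omega$.

Fix an $\eta'$-graph in $G$ and a level $i$ box, and consider the level $i-1$ boxes inside it which meet the graph. In the first setting they differ only in $Y'$, by b), so their factors $\fm(W_{i-1})/n_i$ have sum at most $1$. In the second setting they differ only in $Y''$, by c), so their factors $n_i/\fm(W_i)$ have sum at most $1$, by a). A level $0$ box contains $O(1)$ points. Induction on $i$ therefore bounds both graph norms. Finally, average over the grid using \eqref{eq: averaging} and multiply by a constant.
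\end{proof}

\begin{lemma}\label{lem: adapted}
Fix $0<\eps<1$ and let $s$ be sufficiently large. Let $F$ be a non-zero proper subspace of $\R^d$. Suppose that $[\omega]_\eta\le1$ and that $|y-\tilde y|\le s$ on $X$. Then there is a weight $w$ which dominates $\omega$ for every $\bV\in\cK$ which is $s^{-\eps}$-adapted to $F$, and which satisfies $w(\Gamma,V)\lesssim1$ for all $V$-sheets. The constant is independent of $s$ and $F$.
\end{lemma}

\begin{proof}
Rotate so that $y'=\pi_Fy$ and $y''=\pi_{F^\perp}y$, and apply Lemma~\ref{lem: factor} with $\gamma':=\max\{\gamma,1-\eps\}$. Apply the induction hypothesis to $\omega'$ in the first setting, with a large constant $A'$ in place of $A$, once for each set in the list of Lemma~\ref{lem: gap} whose ambient dimension is $\dim F$. Let $w'$ be the sum of the resulting weights. Construct $w''$ from $\omega''$ in the same way, and put
\[
w(x,V):=\begin{cases}w'(x,\pi_FV)&\text{if }|\pi_{F^\perp}v|\le s^{-\eps}|v|\text{ on }V,\\ w''(x,\pi_{F^\perp}V)&\text{if }|\pi_{F^\perp}v|\geq\alpha|v|\text{ on }V,\\ 0&\text{otherwise.}\end{cases}
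\]
For an adapted tuple we have $\prod_jw(x,V_j)^{c_j}\geq\omega'(x)\omega''(x)\geq\omega(x)$.

On a $V$-sheet, $y-\tilde y=v+O(\langle y-\tilde y\rangle^\gamma)$ with $v=\pi_V(y-\tilde y)$. In the first case it follows that $|y''-\tilde y''|\lesssim\langle y-\tilde y\rangle^{\gamma'}$, and hence that $\langle y-\tilde y\rangle\lesssim\langle y'-\tilde y'\rangle$. The sheet is therefore a $\pi_FV$-sheet of the first setting, provided $A'$ is large. In the second case $\langle y-\tilde y\rangle\lesssim\langle y''-\tilde y''\rangle$, so it is a $\pi_{F^\perp}V$-sheet of the second setting. In either case $w(\Gamma,V)\lesssim1$.
\end{proof}

\subsection{Recursive step}
Now take a grid with exponents $1$ for $y$ and $(1+\eta/2)\gamma_\iota$ for $z_\iota$, and write its boxes as $Y\times Z$. Choose $\delta$ small, put $\tau:=\theta\delta/8$ with $\theta$ as in Lemma~\ref{lem: refine}, and then choose $s_0$ large. Note that $s_{i-1}\le s_i^{1-4\tau}$. The grid has the following properties.
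\begin{enumerate}
\item[(G1)] If the $y$ coordinates of some good points of a sheet lie in one level $i$ cube, then the points lie in one level $i$ box. This follows from \eqref{eq: good}, since $|z_\iota-\tilde z_\iota|\lesssim s_i^{\gamma_\iota}$.
\item[(G2)] If $Z$ has level $i$, and a cube $Y$ is partitioned into cubes $Y'$ of level $i-1$, or of level $i-2$, then $\sum_{Y'}\fm(Y'\times Z)\le\fm(Y\times Z)$. Indeed, $s_i^{1+\eta/2}\le s_i^{(1-2\delta)(1-\tau)(1+\eta)}$, so the union of the maximising $\eta$-graphs is an $\eta$-graph.
\item[(G3)] The $y$ coordinates of a $V$-sheet in a level $i$ box lie within $s_i^{1-3\delta}$ of the translate of $V$ through any one of them. This holds because $\gamma<1-3\delta$. The distance is at most $s_{i-1}$ if $i\geq1$, and at most $s_{i-2}/2$ if $i\geq2$.
\end{enumerate}

For a level $i$ cube $Y$, let $Y^\circ$ consist of its points at distance at least $s_i^{1-\tau}/2$ from the boundary. Fix $\chi_Y\in C_c^\infty(\inter Y)$ with $0\le\chi_Y\le1$ and $\|D^2\chi_Y\|_\infty\lesssim s_i^{2\tau-2}$, which equals $1$ at distance at least $s_i^{1-\tau}/4$ from the boundary. If a level $i-1$ cube $Y'\subset Y$ contains the $y$ coordinate of a good point, then $3Y'\subseteq Y^\circ$.

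\begin{definition}\label{def: bound}
Let $W=Y\times Z$ be a box of level $i\geq1$. A \emph{potential} for $W$ is a pair $(\psi,\Lambda)$, where $\psi$ is convex and $\Lambda$-Lipschitz on $Y$ and
\[
M\psi(\inter Y')\geq\fm(Y'\times Z)\qquad\text{for every level $i-1$ cube }Y'\subset Y.
\]
Its \emph{budget} on an affine subspace $L$ is
\[
b(L):=\int\chi_Y\,\ud M_L\psi+s_i^{-\tau}\Lambda^{\dim L}.
\]
We call $\fK\geq1$ a \emph{bound at level $i$} if, for every such box and potential, there is a weight $w$ on $G\cap W$ which dominates $\omega$ for all $\bV\in\cK$ and satisfies
\[
w(\Gamma,V)\le\fK\,b(L)
\]
whenever $\Gamma\subseteq G\cap W$ is a $V$-sheet whose $y$ coordinates lie within $s_{i-1}$ of a translate $L$ of $V$.
\end{definition}

There is a bound of size $O(1)$ at level $1$. Indeed, a level $1$ box contains $O(1)$ points, and $\omega\lesssim\Lambda^d$ at its good points, so we may take $w(x,V)=C\Lambda^{\dim V}$.

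By (G2) and Lemma~\ref{lem: refine} i), every box $W$ of level $i\geq1$ has a potential with $\Lambda\lesssim\fm(W)^{1/d}$. So if $\fK$ is a bound at level $i$, then by (G3) there is a weight on $G\cap W$ which dominates $\omega$ for all $\bV\in\cK$ and satisfies
\begin{equation}\label{eq: fresh}
w(\Gamma,V)\lesssim\fK\,\fm(W)^{\dim V/d}\qquad\text{for all $V$-sheets }\Gamma\subseteq G\cap W.
\end{equation}

\begin{lemma}\label{lem: step}
There are constants $c,C>0$ such that, if $2\le i\le N$ and $\fK$ is a bound at level $i-1$, then $(1+Cs_i^{-c})\max\{\fK,C\}$ is a bound at level $i$.
\end{lemma}

\begin{proof}[Proof (of Proposition~\ref{prop: weights})]
Since $\prod_i(1+Cs_i^{-c})$ converges, there is a bound of size $O(1)$ at level $N$. Apply \eqref{eq: fresh} to the level $N$ box containing $G$, and average over the grid using \eqref{eq: averaging}.
\end{proof}

\begin{proof}[Proof (of Lemma~\ref{lem: step})]
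Fix a box $W=Y\times Z$ of level $i$ and a potential $(\psi,\Lambda)$. Let $\Gamma$, $V$ and $L$ be as in Definition~\ref{def: bound}, with $\Gamma\neq\emptyset$, and put $\kappa:=\dim V$. The weight constructed below does not depend on $\Gamma$ or $L$.\medskip

\noindent\underline{Refining the potential.} For $a=1,2$, let $\nu_a$ spread the mass $\fm(Y'\times Z)$ uniformly over each level $i-a$ cube $Y'\subset Y$. By (G2), Lemma~\ref{lem: refine} ii) applies to both measures with $h=s_{i-1}/s_i\le s_i^{-\delta/2}$. We obtain convex $\Lambda$-Lipschitz functions $\psi_a$ on $\R^d$ with
\[
M\psi_a\geq\nu_a,\qquad\|\psi_a-\psi\|_{L^\infty(Y)}\lesssim s_i^{1-4\tau}\Lambda .
\]
Put
\[
\phi_1:=\tfrac12(\psi_1+\psi_2)*\vartheta_{s_{i-1}},\qquad\phi_2:=\psi_2*\vartheta_{s_{i-2}} .
\]
Let $L'=L+v$, with $|v|\le s_{i-1}$, pass through the $y$ coordinate of a point of $\Gamma$. By (G3), all $y$ coordinates of $\Gamma$ lie within $s_{i-2}/2$ of $L'$. The functions $\phi_a(\cdot+v)$ are within $O(s_i^{1-4\tau}\Lambda)$ of $\psi$ on $Y$, and $\chi_Y=1$ on $Y^\circ-v$. Lemma~\ref{lem: comparison} gives
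\begin{equation}\label{eq: budget}
M_{L'}\phi_a(Y^\circ)\le\int\chi_Y\,\ud M_L\psi+C_ds_i^{-2\tau}\Lambda^\kappa\le b(L),\qquad a=1,2.
\end{equation}
The last step holds because $C_d$ depends only on $d$ and $s_0$ is large.

A \emph{child} is a level $i-1$ box $W'=Y'\times Z'\subset W$ which meets $G$. To each child we attach the matrix
\[
B=B(W'):=B_{Y'}(\psi_1+\psi_2).
\]
Lemma~\ref{lem: Hessian} i), applied to $\psi_1$, shows that $\det B\geq\fm(W')>0$. By (G1), the children which meet $\Gamma$ have distinct cubes $Y'$. The cubes $3Y'$ then have bounded overlap and lie in $Y^\circ$. So Lemma~\ref{lem: Hessian} iii) and \eqref{eq: budget} give
\begin{equation}\label{eq: sums}
\sum_{W'\cap\Gamma\ne\emptyset}M_{L'}\phi_2(Y')\le b(L),\qquad\sum_{W'\cap\Gamma\ne\emptyset}\det(B(W')|_V)\lesssim b(L).
\end{equation}
It is important that the first inequality has constant $1$.

Put $K:=s_i^{\tau/(4d^2)}$. Call a child \emph{eccentric} if two consecutive eigenvalues of $B$ have ratio at least $K$, and \emph{round} otherwise. If $d=1$, all children are round. We define $w$ separately on each child.\medskip

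\noindent\underline{Round children.} Here $\|B\|^\kappa\le s_i^{\tau/4}\det(B|_V)$. By Lemma~\ref{lem: Hessian} ii), $\psi_2-l$ is $C\|B\|$-Lipschitz on $2Y'$ for some affine $l$. Since $M\psi_2\geq\nu_2$ and $Z'\subseteq Z$, the pair $(\psi_2-l,C\|B\|)$ is a potential for $W'$. Let $w$ be the weight which the bound $\fK$ provides for it. Then
\[
w(\Gamma\cap W',V)\le\fK\Big(\int\chi_{Y'}\,\ud M_{L'}\psi_2+Cs_{i-1}^{-\tau}\|B\|^\kappa\Big).
\]
On $Y'$, the function $\phi_2-l$ is $C\|B\|$-Lipschitz and differs from $\psi_2-l$ by $O(s_{i-2}\|B\|)$. By Lemma~\ref{lem: comparison}, replacing $\psi_2$ with $\phi_2$ changes the integral by $O(s_{i-1}^{-2\tau}\|B\|^\kappa)$. As $s_{i-1}\geq s_i^{1/2}$, we conclude that
\begin{equation}\label{eq: round}
w(\Gamma\cap W',V)\le\fK\,M_{L'}\phi_2(Y')+C\fK s_i^{-\tau/4}\det(B|_V).
\end{equation}

\noindent\underline{Eccentric children.} Apply Lemma~\ref{lem: gap} to $B$, and let $F$ be the resulting subspace. We take $w:=w^1+w^2$, with one term for each alternative of that lemma.

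Let $w^0$ be the weight given by \eqref{eq: fresh} for $W'$, and put
\[
w^1(x,V):=CK^{-\alpha/|\bc|}\det(B|_V)\,\fm(W')^{-\dim V/d}\,w^0(x,V).
\]
Since $\sum_jc_j\dim V_j=d$ and $\det B\geq\fm(W')$, we have
\[
\prod_jw^1(x,V_j)^{c_j}\geq C^{|\bc|}K^{-\alpha}\Phi(\bV,B)\,\omega(x).
\]
So, for large $C$, the weight $w^1$ dominates $\omega$ for the tuples with $\Phi(\bV,B)\gtrsim K^\alpha$. Also
\[
w^1(\Gamma\cap W',V)\lesssim\fK K^{-\alpha/|\bc|}\det(B|_V).
\]

The remaining tuples are $K^{-1/4}$-adapted to $F$. Let $W''=Y''\times Z''\subset W'$ be a level $i-2$ box which meets $G$. Apply Lemma~\ref{lem: adapted} to $\omega/\fm(W'')$ on $G\cap W''$, with $s=s_i$ and $\eps=\tau/(16d^2)$, and call the resulting weight $\tilde w$. On $G\cap W''$ put
\[
w^2(x,V):=C\det\big((B_{Y''}\psi_2)|_V\big)\,\tilde w(x,V).
\]
By Lemma~\ref{lem: Hessian} i), $\det B_{Y''}\psi_2\geq\fm(W'')$. As $\Delta\gtrsim1$ on $\cK$, for large $C$ the weight $w^2$ dominates $\omega$ for the adapted tuples. By (G1), the boxes $W''$ which meet $\Gamma$ have distinct cubes $Y''$, and these satisfy $3Y''\subset Y'$. Lemma~\ref{lem: Hessian} iii) therefore gives
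\[
w^2(\Gamma\cap W',V)\lesssim\sum_{W''\cap\Gamma\ne\emptyset}M_{L'}\phi_2(3Y'')\lesssim M_{L'}\phi_2(Y').
\]
The constant here does not involve $\fK$. Altogether,
\begin{equation}\label{eq: eccentric}
w(\Gamma\cap W',V)\le C\,M_{L'}\phi_2(Y')+C\fK K^{-\alpha/|\bc|}\det(B|_V).
\end{equation}

\noindent\underline{Conclusion.} The weight $w$ dominates $\omega$ on $G\cap W$ for every $\bV\in\cK$. Summing \eqref{eq: round} and \eqref{eq: eccentric} by means of \eqref{eq: sums} gives
\[
w(\Gamma,V)\le\big(\max\{\fK,C\}+C\fK s_i^{-c}\big)\,b(L),
\]
as required.
\end{proof}

\section{General data}\label{sec: general}

It remains to prove \eqref{eq: Kakeya} for an arbitrary balanced datum. Choose the $\cV_j$ so that Lemma~\ref{lem: det} holds on their product. The inequality is trivial for bounded $R$, so we may assume that
\[
\eps:=1/\log\log R
\]
is small. We can afford to lose any fixed power of $\eps^{-1}$.

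\subsection{Normalisation}
We may take $g_j=\sum_{\Gamma\in\mathcal G_j}a_\Gamma1_\Gamma$, where $a_\Gamma>0$ and $\sum_{\mathcal G_j}a_\Gamma\le1$. We must show that $\sum_X\prod_jg_j^{p_j}\le\eps^{-C}$. Partition each $\cV_j$ into caps of diameter at most $\eps^{C_1}$, where $C_1$ is a large constant. At the cost of a power of $\eps^{-1}$, we may assume that for each $j$ the directions $V_\Gamma$, $\Gamma\in\mathcal G_j$, lie in a single cap. Pick $V_j$ in that cap.

Lemma~\ref{lem: det} gives $B_0$ with $\|B_0^{\pm1}\|\le\eps^{-C}$ and $\Phi(\bV,B_0)\le(1+\eps^2)\Delta(\bV)$, where $C$ is independent of $C_1$. If $C_1$ is large, the H\"older continuity of $\Delta$ shows that $\Phi(\bV',B_0)\le(1+2\eps^2)\Delta(\bV')$ for every tuple $\bV'$ drawn from the caps. Now apply the linear map $B_0^{1/2}$ to $X$, the sheets and the caps, and note that
\[
\Phi(B_0^{1/2}\bV',B)=\frac{\Phi(\bV',B_0^{1/2}BB_0^{1/2})}{\Phi(\bV',B_0)}.
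\]
Keeping the same notation, we arrive at the following situation. The set $X$ is $\eps^C$-separated and has diameter at most $R^2$. The sheets have constant $A\le\eps^{-C}$, and $\|\pi_{V_\Gamma}-\pi_{V_j}\|\le\eps^3$ for $\Gamma\in\mathcal G_j$. Finally,
\begin{equation}\label{eq: sharp det}
\det B\le(1+2\eps^2)\prod_j\det(B|_{V_j'})^{c_j}
\end{equation}
for all positive semidefinite $B$ and all $\bV'$ drawn from the caps.

Testing \eqref{eq: sharp det} on $B=I\pm\eps H$, with $H$ symmetric and $\|H\|\le1$, gives
\begin{equation}\label{eq: isotropic}
\sum_jc_j\pi_{V_j'}=I+O(\eps),\qquad\text{and hence}\qquad\sum_jp_j\pi_{V_j^\perp}=I+O(\eps).
\end{equation}
Since the datum is balanced, we also have $\sum_jp_j\dim V_j^\perp=n$.

\subsection{An almost sharp inequality for planes}
The next lemma follows from the transport argument of \cite{HJ,BC}, with a Gaussian target to control the constant.

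\begin{lemma}\label{lem: sharp}
For each $j$, let $H_j=\sum_\Gamma h_\Gamma\circ\pi_{V_\Gamma^\perp}$, where $\Gamma$ ranges over a subset of $\mathcal G_j$ and $h_\Gamma$ is a positive continuous function on $V_\Gamma^\perp$. Then
\[
\int_{\R^n}\prod_jH_j^{p_j}\le(1+C\eps)\prod_j\Big(\sum_\Gamma\int h_\Gamma\Big)^{p_j}.
\]
\end{lemma}

\begin{proof}
We may assume that no sum is empty. Let $\Omega$ be a ball, and let $\omega$ be the probability density on $\Omega$ proportional to $\prod_jH_j^{p_j}$. By \cite{Brenier} and \cite[Theorem 4.4]{McCann}, there is a convex $\psi$ on $\Omega$ with $\omega=e^{-\pi|\nabla\psi|^2}\det D^2\psi$ almost everywhere, where $D^2\psi$ now denotes the Alexandrov Hessian. Put
\[
w(x,V):=1_\Omega(x)e^{-\pi(1-C\eps)|\pi_V\nabla\psi(x)|^2}\det(D^2\psi(x)|_V).
\]
On almost every translate $L$ of $V$, the change of variables by $\nabla(\psi|_L)$ gives
\[
\int_Lw(\cdot,V)\le\int_Ve^{-\pi(1-C\eps)|\xi|^2}\,\ud\xi=1+O(\eps).
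\]
Thus $w_j:=\min_{\Gamma\in\mathcal G_j}w(\cdot,V_\Gamma)$ satisfies $\int w_jH_j\le(1+O(\eps))\sum_\Gamma\int h_\Gamma$. By \eqref{eq: sharp det} and \eqref{eq: isotropic}, we have $\omega\le(1+2\eps^2)\prod_jw_j^{c_j}$. Conclude by H\"older's inequality as in \eqref{eq: factorised}, and let $\Omega$ increase to $\R^n$.
\end{proof}

\subsection{Iteration}
The last step is a version of Ball's convolution inequality \cite{Ball}, used as in \cite{BBBCF}. For $a\geq0$ put $e_a(u):=\exp(-\pi(|u|-a)_+^2)$. For small $a$, its integral over any subspace is $1+O(a)$. For $\Gamma\in\mathcal G_j$ and $r>0$, define
\[
H_{\Gamma,r}(x):=\max\big\{e_\eps\big(\pi_{V_j^\perp}(x-x')/r\big):x'\in\Gamma,\ |x-x'|\le2r/\eps\big\},
\]
where $\max\emptyset:=0$. Put
\[
H_{j,r}:=\sum_{\Gamma\in\mathcal G_j}a_\Gamma H_{\Gamma,r},\qquad\cQ(r):=r^{-n}\int_{\R^n}\prod_jH_{j,r}^{p_j}.
\]
Fix $\delta>0$ with $(1+\delta)\gamma<1$, and let $r_0:=\eps^{-C_2}$ for a large constant $C_2$.

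\begin{lemma}\label{lem: Ball}
If $r\geq r_0$ and $s:=r^{1+\delta}$, then $\cQ(r)\le(1+C\eps)\cQ(s)$.
\end{lemma}

\begin{proof}
By \eqref{eq: isotropic}, the integral of $\prod_je_0(\pi_{V_j^\perp}u)^{p_j}$ over $|u|\le1/\eps$ is at least $1-C\eps$. Therefore $(1-C\eps)\cQ(r)$ is at most
\begin{equation}\label{eq: Ball}
s^{-n}\int_{\R^n}r^{-n}\int_{|z-x|\le s/\eps}\prod_j\Big(H_{j,r}(z)\,e_0\big(\pi_{V_j^\perp}(x-z)/s\big)\Big)^{p_j}\,\ud z\,\ud x .
\end{equation}
Fix $x$. For each $\Gamma$ with $H_{\Gamma,s}(x)>0$, choose $x_\Gamma\in\Gamma$ within $2s/\eps$ of $x$. Suppose that $|z-x|\le s/\eps$, and that the maximum defining $H_{\Gamma,r}(z)$ is attained at $x'$. Since $|z-x'|\le2r/\eps\le\eps s$, we have $|x-x'|\le2s/\eps$ and
\[
e_0\big(\pi_{V_j^\perp}(x-z)/s\big)\le H_{\Gamma,s}(x).
\]
Moreover, by the sheet condition and the choice of $r_0$,
\begin{align*}
|\pi_{V_\Gamma^\perp}(z-x_\Gamma)|&\le|\pi_{V_j^\perp}(z-x')|+2\eps^2r+A(5s/\eps)^\gamma\\
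&\le|\pi_{V_j^\perp}(z-x')|+\eps r .
\end{align*}
It follows that
\[
H_{j,r}(z)\,e_0\big(\pi_{V_j^\perp}(x-z)/s\big)\le\sum_{\Gamma\in\mathcal G_j}a_\Gamma H_{\Gamma,s}(x)\,e_{2\eps}\big(\pi_{V_\Gamma^\perp}(z-x_\Gamma)/r\big).
\]
By Lemma~\ref{lem: sharp}, the inner integral in \eqref{eq: Ball} is at most $(1+C\eps)r^n\prod_jH_{j,s}(x)^{p_j}$. Integrating in $x$ completes the proof.
\end{proof}

\begin{proof}[Proof (of Theorem~\ref{thm: Kakeya} for general data)]
For $x\in X$ we have $H_{j,r_0}\geq g_j(x)$ on $B(x,1)$. Since $X$ is $\eps^C$-separated,
\[
\sum_X\prod_jg_j^{p_j}\le\eps^{-C}\cQ(r_0).
\]
After $O(\log\log R)=O(1/\eps)$ applications of Lemma~\ref{lem: Ball}, we obtain $\cQ(r_0)\lesssim\cQ(r)$ for some $r\geq R^2$. At this scale each $H_{j,r}$ is at most $1$ and is supported in a ball of radius $3r/\eps$. Hence $\cQ(r)\lesssim\eps^{-n}$, and \eqref{eq: Kakeya} follows.
\end{proof}

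\end{document}
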